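\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, mathtools}
\usepackage{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\cb}{\bar c}
\newcommand{\ch}{\hat c}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
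\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Scalar curvature rigidity of spheres with many punctures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov conjectured that Llarull's rigidity theorem holds for arbitrary, possibly incomplete, metrics on the round $n$-sphere with finitely many points removed. In this paper we prove the conjecture for punctures that are at least $C/n$ apart, and disprove it, in every dimension, for punctures that are $c/n$-dense. Here $c$ and $C$ are universal constants. We also prove rigidity for the complement of any set of at most $(c\log n)^n$ points, and for the complement of any $k$-dimensional submanifold with normal injectivity radius at least $C(k+1)/n$.
\end{abstract}
\maketitle

\section{Introduction}

The round sphere $(\sph^n,g_{st})$ is the basic example of a positively curved space that is rigid for scalar curvature. By a theorem of Llarull \cite{Llarull}, the only metric $g$ on $\sph^n$ with $g\geq g_{st}$ and $\Sc_g\geq n(n-1)$ is $g_{st}$. More generally, a distance non-increasing map of non-zero degree from a closed connected spin $n$-manifold with $\Sc\geq n(n-1)$ to $\sph^n$ is an isometry. Goette--Semmelmann \cite{GS} extended the theorem to other targets, Lott \cite{Lott} and Cecchini--Zeidler \cite{CZ} to manifolds with boundary, and G.~Wang, J.~Wang, Xie and Zhu \cite{WWXZ} recently removed the spin assumption.

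Gromov asked which closed sets $\Sigma$ can be deleted from the sphere without losing rigidity \cite[Section 10.9]{GromovIneq}, \cite[Section 3.9]{GromovFour}. He conjectured that every finite set can be deleted \cite{GromovDozen, GromovFour}; see also the introduction of \cite{BBHW}. The difficulty is that nothing is assumed about the metric near $\Sigma$.

The complement of two antipodal points is a warped product, and this case is well understood. Gromov outlined a proof by $\mu$-bubbles \cite{GromovFour}, Hu--Liu--Shi \cite{HLS} and Hirsch--Kazaras--Khuri--Zhang \cite{HKKZ} treated dimension three, and Wang--Xie \cite{WX} and B\"ar--Brendle--Hanke--Wang \cite{BBHW} all dimensions $n\geq3$. For other finite sets, the results in the literature need a further hypothesis on the metric: either it is complete \cite{GromovFour}, or it is uniformly equivalent to a smooth metric, as in the theorem of Chu--Lee--Zhu \cite{CLZ} and its extensions \cite{WXinfty, WWX}. Without such hypotheses, Xie \cite{Xie} proved a non-sharp inequality for subsets of an open hemisphere, with an error that tends to zero as $n\to\infty$. Exact rigidity beyond the antipodal case is recorded as an open problem in \cite[Section 1]{WXinfty}.

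In this paper, we show that the answer depends on the spacing of the punctures, and that the critical spacing has order $1/n$. We use the following terminology.

\begin{definition}\label{def:removable}
A closed set $\Sigma\subset\sph^n$ with connected complement is \emph{removable} if the following holds. Let $(N,\bar g)$ be any connected, possibly incomplete, spin Riemannian $n$-manifold without boundary such that $\Sc_{\bar g}\geq n(n-1)$. Then every smooth, proper, distance non-increasing map $f\colon N\to\sph^n\setminus\Sigma$ of non-zero degree is an isometry.
\end{definition}

In particular, if $\Sigma$ is removable, then $g_{st}$ is the only metric on $\sph^n\setminus\Sigma$ with $g\geq g_{st}$ and $\Sc_g\geq n(n-1)$. A constant is called \emph{universal} if it is independent of all data, including the dimension. Our main theorem is the following.

\begin{theorem}\label{thm:main}
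There is a universal constant $C>0$ with the following property. Let $\Sigma\subset\sph^n$ be a closed smooth submanifold whose components have dimension at most $k$. If the normal injectivity radius of $\Sigma$ is at least $C(k+1)/n$, then $\Sigma$ is removable. In particular, every finite set whose points have pairwise distance at least $2C/n$ is removable.
\end{theorem}

Such a finite set can have $(n/2C)^n$ points and meet every ball of radius $2C/n$. The next theorem shows that the order $1/n$ is optimal. We call $\Sigma$ \emph{$\delta$-dense} if every point of $\sph^n$ is within distance $\delta$ of $\Sigma$.

\begin{theorem}\label{thm:counter}
There is a universal constant $c>0$ with the following property. If $n\geq2$ and $\Sigma\subset\sph^n$ is closed and $\delta$-dense, then $\sph^n\setminus\Sigma$ carries a smooth metric $g\geq g_{st}$ with $\Sc_g\geq c\,\delta^{-2}$. In particular, Gromov's conjecture is false in every dimension, and it fails for some set of at most $(Cn)^n$ points, with $C$ universal.
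\end{theorem}

One can measure the failure of extremality by the number
\[ \mathfrak S(\Sigma)=\sup\{\inf\Sc_g : g\geq g_{st}\text{ on }\sph^n\setminus\Sigma\}. \]
We determine it up to universal constants when $\Sigma$ is a \emph{$\delta$-net}, that is, a $\delta$-dense set whose points have pairwise distance at least $\delta$.

\begin{theorem}\label{thm:nets}
There are universal constants $c,C>0$ such that, for all $n\geq2$, $0<\delta\leq1$ and every $\delta$-net $\Sigma\subset\sph^n$,
\[ \max\{n(n-1),\,c\,\delta^{-2}\}\leq\mathfrak S(\Sigma)\leq\max\{n(n-1),\,C\delta^{-2}\}. \]
\end{theorem}

If nothing is assumed about the position of the punctures, the conjecture still holds for a super-exponential number of them.

\begin{theorem}\label{thm:many}
There is a universal constant $c>0$ such that every subset of $\sph^n$, $n\geq2$, with at most $(c\log n)^n$ points is removable.
\end{theorem}

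We have not optimized the constants. Theorems \ref{thm:main} and \ref{thm:many} give new information only when $n$ is large, whereas Theorems \ref{thm:counter} and \ref{thm:nets} do so in every dimension.

Let us describe the proof of rigidity. As in \cite{CZ, WX, BBHW}, we use Dirac operators with a potential that is large near $\Sigma$. In those papers the potential is dictated by the warping function. Here we attach a twisting connection and a potential to an \emph{arbitrary} pair of functions $(w,h)$ on the sphere, with $w>0$. The zeroth order term of the resulting Weitzenb\"ock formula vanishes on the spinors that give equality in Llarull's theorem, whatever $w$ and $h$ are. On the other spinors it is positive under an explicit differential inequality (Proposition \ref{prop:key}). This inequality is flexible enough to let the potential blow up within distance $O(1/n)$ of each puncture, with no loss in the estimate. A solution is then found by placing the operator in a loop of non-zero degree.

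Several ingredients come from earlier work. The Penrose operator is used as in \cite{CZ}. Modifying the twisting connection, and absorbing small errors by a Poincar\'e inequality, are ideas of \cite{WX}. One-parameter families of operators were applied to Llarull's theorem by Li--Su--Wang \cite{LSW}; see also \cite{LZ}. Clifford-valued potentials appear in \cite{WXY}, and estimates by trace norms in \cite{Listing, GromovFour}. Theorem \ref{thm:counter} is a quantitative form of the familiar fact that open manifolds carry metrics of positive scalar curvature.

The paper is arranged as follows. Section \ref{sec:estimates} contains the estimates for the Dirac operators. In Section \ref{sec:criterion} we prove rigidity for a class of subsets that we call thin. In Section \ref{sec:rigid} we deduce Theorems \ref{thm:main} and \ref{thm:many}. Theorems \ref{thm:counter} and \ref{thm:nets} are proved in Section \ref{sec:counter}.

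\section{Some estimates for Dirac operators with potentials}\label{sec:estimates}

We regard $\sph^n$ as the unit sphere in $\R^{n+1}$ and write $x$ for the position vector. Gradients and Hessians on $\sph^n$ refer to $g_{st}$. We write $\partial_v$ for the directional derivative of $\R^{n+1}$-valued maps, and $|A|_1$ for the sum of the singular values of a linear map $A$.

\subsection{The operators and their index}
Let $(X,\bar g)$ be a compact spin $n$-manifold with boundary and $f\colon X\to\sph^n$ a distance non-increasing smooth map. Functions on $\sph^n$ are pulled back to $X$ without change of notation. Take an irreducible Hermitian module of the complex Clifford algebra on $2n+1$ generators, let $\mathrm{Spin}(n)$ act through the first $n$ generators, and let $S\to X$ be the associated bundle. It carries a skew-adjoint action $\cb$ of $TX$ and a self-adjoint action $\ch$ of $\R^{n+1}$, with
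\[ \cb(\xi)^2=-|\xi|^2,\qquad \ch(y)^2=|y|^2,\qquad \cb(\xi)\ch(y)=-\ch(y)\cb(\xi). \]
For $a,a'\in\R^{n+1}$, define $a\wedge a'\in\mathfrak{so}(n+1)$ and its spin lift by
\[ (a\wedge a')y=\langle a',y\rangle a-\langle a,y\rangle a',\qquad \ch(a\wedge a')=\tfrac14[\ch(a),\ch(a')]. \]
Thus $[\ch(A),\ch(y)]=\ch(Ay)$ for $A\in\mathfrak{so}(n+1)$.

A \emph{pair} $(W,Y)$ consists of two smooth $\R^{n+1}$-valued maps defined near $f(X)$, with $Y\neq0$ on $f(\partial X)$. The map $W$ defines a metric connection
\[ \nabla^W_v=\partial_v+v\wedge W \]
on the trivial $\R^{n+1}$-bundle. We denote its curvature by $F$. On $S$ we use the connection $\nabla_\xi=\nabla^{\mathrm{spin}}_\xi+\ch(f_*\xi\wedge W)$, with Dirac operator $D$. Set
\[ \cD=D+\frac n2\,\ch(Y),\qquad \cQ_\xi=\nabla_\xi-\frac12\,\cb(\xi)\ch(Y). \]
Let $\nu$ be the outer unit normal, $\widehat Y=Y/|Y|$ and $\chi=\ch(\widehat Y)\cb(\nu)$. Then $\chi$ is a self-adjoint involution that anticommutes with $\cb(\nu)$ and commutes with $\cb(\xi)$ for $\xi\in T\partial X$. Hence $\chi s=s$ is a self-adjoint elliptic boundary condition. A \emph{solution} for $(W,Y)$ is a section $s$ with $\cD s=0$ on $X$ and $\chi s=s$ on $\partial X$.

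For a linear map $L\colon T_pX\to T_{f(p)}\sph^n$ and an orthonormal basis $\{e_j\}$ of $T_pX$, put $\cb_j=\cb(e_j)$ and define the self-adjoint endomorphism
\begin{equation}\label{eq:R}
\cR(L)=\frac{n(n-1)}4(1+|Y|^2)-\frac{n-1}2\sum_j\ch(\nabla^W_{Le_j}Y)\cb_j+\frac12\sum_{i\neq j}\cb_i\cb_j\,\ch\big(F(Le_i,Le_j)\big).
\end{equation}
On $\partial X$ we take $e_n=\nu$ and define
\[ \cH=\sum_{j<n}\Big(|Y|-|W|-|\partial_{f_*e_j}\widehat Y|-|\nabla_{e_j}\nu|\Big). \]

\begin{lemma}\label{lem:integral}
If $\Sc_{\bar g}\geq n(n-1)$, then every solution $s$ satisfies
\[ \int_X|\cQ s|^2+\int_X\langle\cR(df)s,s\rangle+\frac12\int_{\partial X}\cH|s|^2\leq0. \]
\end{lemma}
\begin{proof}
Since $Ds=-\frac n2\ch(Y)s$, we have $\cQ_\xi s=\nabla_\xi s+\frac1n\cb(\xi)Ds$, and hence $|\nabla s|^2=|\cQ s|^2+\frac1n|Ds|^2$. Let $\cR^F$ be the last term of \eqref{eq:R} for $L=df$, and let $P=\sum_{j<n}\cb(\nu)\cb_j\nabla_{e_j}$. The Lichnerowicz formula gives
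\[ \frac{n-1}n\int_X|Ds|^2=\int_X|\cQ s|^2+\int_X\Big\langle\Big(\frac{\Sc_{\bar g}}4+\cR^F\Big)s,s\Big\rangle-\int_{\partial X}\langle Ps,s\rangle. \]
By the Stokes formula and the boundary condition,
\[ 0=\int_X|\cD s|^2=\int_X\Big(|Ds|^2+\frac{n^2}4|Y|^2|s|^2-\frac n2\sum_j\langle\ch(\nabla^W_{f_*e_j}Y)\cb_js,s\rangle\Big)+\frac n2\int_{\partial X}|Y||s|^2. \]
The involution $\chi$ anticommutes with $\cb(\nu)\cb_j$ for $j<n$. Therefore
\[ 2\langle Ps,s\rangle=\langle(P\chi+\chi P)s,s\rangle=\sum_{j<n}\langle\cb(\nu)\cb_j(\nabla_{e_j}\chi)s,s\rangle, \]
and $|\nabla_{e_j}\chi|\leq|W|+|\partial_{f_*e_j}\widehat Y|+|\nabla_{e_j}\nu|$. Combining these relations proves the lemma.
\end{proof}

We need the following index formula, due to Lott \cite{Lott} in even dimensions; for all dimensions see \cite[Section 2.3 and the appendix]{CHZ}. Let $X'$ be a compact spin $m$-manifold with boundary and $\widehat Y\colon\partial X'\to\sph^{m-1}$ a smooth map. Consider the Dirac operator on the graded spinor bundle of $TX'\oplus\R^m$, with Clifford actions $\cb$ and $\ch$ as above, subject to $\ch(\widehat Y)\cb(\nu)s=s$. Its index is $\pm\deg\widehat Y$.

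\begin{lemma}\label{lem:index}
Let $(W_t,Y_t)$, $t\in\sph^1$, be a smooth loop of pairs. If the map $\widehat Y\colon\partial X\times\sph^1\to\sph^n$ has non-zero degree, then some pair in the loop has a non-zero solution.
\end{lemma}
\begin{proof}
Give $\sph^1$ radius $R$. The graded spinor bundle for $X'=X\times\sph^1$ is $S\oplus S$. Up to terms of order zero, the two halves of its Dirac operator are $\cD_t\pm R^{-1}\partial_t$, with boundary condition $\chi_ts=s$. By the index formula, one of them has non-trivial kernel for every $R$.

Suppose that no pair has a non-zero solution. Then $\|s\|_{H^1(X)}\leq C\|\cD_ts\|_{L^2(X)}$ whenever $\chi_ts=s$, uniformly in $t$. For a section $s$ over $X'$ satisfying the boundary condition, integration by parts expresses $2\,\mathrm{Re}\int_{X'}\langle\partial_ts,\cD_ts\rangle$ through the integrals of $\langle(\partial_t\cD_t)s,s\rangle$ over $X'$ and of $\langle\cb(\nu)s,\partial_ts\rangle$ over $\partial X'$. Both integrands are bounded by $C|s|^2$. For the second, note that $\chi_t\cb(\nu)s=-\cb(\nu)s$ and $(1-\chi_t)\partial_ts=(\partial_t\chi_t)s$. By the trace theorem,
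\[ \|(\cD_t\pm R^{-1}\partial_t)s\|_{L^2(X')}^2\geq(1-C/R)\|\cD_ts\|_{L^2(X')}^2. \]
So both kernels are trivial for large $R$, a contradiction.
\end{proof}

\subsection{Pointwise estimates}
We shall compare $\cR(L)$ with
\[ \cN(L)=\frac12\Big(n-\sum_j\ch(Le_j)\cb_j\Big). \]
By the singular value decomposition, $\sum_j\ch(Ae_j)\cb_j$ has norm at most $|A|_1$ for every linear map $A$. Hence $\cN(L)\geq(n-|L|_1)/2$. For the same reason, on an open set where $W=0$ we have
\begin{equation}\label{eq:flat}
\cR(L)\geq\frac{n(n-1)}4\Big(1+|Y|^2-\frac2n\|L\|\,|dY|_1\Big).
\end{equation}

\begin{lemma}\label{lem:isometry}
Let $a\geq0$ and $a'\in\R$. Suppose that, at some point, $\cR(L)\geq a\,\cN(L)+a'$ for all linear isometries $L$. Then $\cR(df)\geq\frac a2(n-|df|_1)+a'$ at that point.
\end{lemma}
\begin{proof}
Choose orthonormal bases with $df(e_j)=\mu_je_j'$, where $0\leq\mu_j\leq1$. The endomorphism $\cR-a\cN$ is affine in each $\mu_j$ separately. It is therefore a convex combination of its values at the points $\mu\in\{\pm1\}^n$, and these correspond to isometries.
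\end{proof}

From now on, $\cR$ and $\cN$ without an argument refer to an arbitrary linear isometry $L$, which we use to identify $T_pX$ with $T_{f(p)}\sph^n$. Put $\ch_j=\ch(e_j)$ and
\[ \omega_j=\ch_j\cb_j,\qquad T=\sum_j\omega_j,\qquad \cN_j=\sum_{i\neq j}\frac{1-\omega_i}2. \]
The $\omega_j$ are commuting self-adjoint involutions, and they commute with $\ch(x)$. Thus $\cN=(n-T)/2$ has spectrum in $\{0,1,\dots,n\}$. The operator $(\ch_j+\cb_j)/2$ vanishes where $\omega_j=-1$ and raises the eigenvalue of $\cN$ by one.

\begin{proposition}\label{prop:key}
Let $w>0$ and $h$ be smooth functions on an open subset of $\sph^n$, and set
\[ V=\frac{hx-\nabla w}{w},\qquad W=V-x,\qquad \tau=\frac{\nabla h}{w}. \]
At a given point, let $b\geq0$ satisfy $|V|^2\geq1+2b$, and put $\Pi=|w^{-1}\Hess w-b\,g_{st}|_1$. Write $\cR_Y$ for the endomorphism \eqref{eq:R} of the pair $(W,Y)$. Then
\begin{equation}\label{eq:key}
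\cR_V\geq\big((n-1)(1+b)-\Pi-2|\tau|\big)\,\cN.
\end{equation}
Moreover, for every smooth $\R^{n+1}$-valued map $Z$,
\begin{equation}\label{eq:perturb}
\cR_{V+Z}=\cR_V+\frac{n-1}2\cL(Z)+\frac{n(n-1)}4|Z|^2,
\end{equation}
where $\cL(Z)=n\langle V,Z\rangle-\sum_j\ch(\nabla^W_{e_j}Z)\cb_j$ satisfies
\begin{equation}\label{eq:L}
\cL(x)=2\langle V,x\rangle\,\cN,\qquad \cL(W)\geq nb-\Pi-|\tau|.
\end{equation}
\end{proposition}
\begin{proof}
Put $q=1+|V|^2$ and $Bv=v+w^{-1}\Hess w(v)-\langle\tau,v\rangle x$. Differentiating $wV$ and using $\partial_v\nabla w=\Hess w(v)-dw(v)x$, we find
\[ \partial_vV=\langle\tau,v\rangle x+\langle V,x\rangle v-w^{-1}\Hess w(v)+\langle v,V\rangle W. \]
It follows that
\begin{equation}\label{eq:nablaV}
\nabla^W_vV=qv-Bv,\qquad \nabla^W_vx=\langle V,x\rangle v.
\end{equation}
We have $F(v,v')=v'\wedge\partial_vW-v\wedge\partial_{v'}W+[v\wedge W,v'\wedge W]$, where
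\[ [v\wedge W,v'\wedge W]=\langle v',W\rangle v\wedge W-\langle v,W\rangle v'\wedge W-|W|^2v\wedge v'. \]
Since $|W|^2=q-2\langle V,x\rangle$, line \eqref{eq:nablaV} gives $\langle v,W\rangle W-\partial_vW=Bv-\langle V,x\rangle v$. Hence
\[ F(v,v')=v\wedge Bv'-v'\wedge Bv-q\,v\wedge v'. \]

Choose the $e_j$ to diagonalize $\Hess w$. Then $Be_j=(1+b+\pi_j)e_j-\tau_jx$ with $\sum|\pi_j|=\Pi$. Set
\[ B_j=\ch(Be_j)\cb_j=(1+b+\pi_j)\omega_j-\tau_j\ch(x)\cb_j. \]
For $i\neq j$ we have $e_i\perp Be_j$ and $\cb_i\cb_j\ch_i\ch(Be_j)=-\omega_iB_j$. The three terms of \eqref{eq:R} are therefore
\[ \frac{n(n-1)}4q,\qquad \frac{n-1}2\Big(\sum_jB_j-qT\Big),\qquad -\frac12\sum_j(T-\omega_j)B_j+\frac q4(T^2-n). \]
Their sum is
\begin{equation}\label{eq:identity}
\cR_V=\sum_j\cN_jB_j+q\,\cN(\cN-1).
\end{equation}
Now
\[ \sum_j\cN_j\omega_j=(n-1)\cN-2\cN(\cN-1),\qquad \sum_j\pi_j\cN_j\omega_j\geq-\Pi\,\cN. \]
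Let $a=(\ch(\tau)+\cb(\tau))/2$. Then $\|a\|\leq|\tau|$ and $\sum_j\tau_j\cN_j\cb_j=a\cN-\cN a^*$. Decomposing $s=\sum s_k$ with $\cN s_k=ks_k$, we obtain
\[ \Big|\sum_j\tau_j\langle\cN_j\ch(x)\cb_js,s\rangle\Big|\leq2|\tau|\sum_kk|s_k||s_{k+1}|\leq2|\tau|\langle\cN s,s\rangle. \]
As $q\geq2(1+b)$ and $\cN(\cN-1)\geq0$, inequality \eqref{eq:key} follows.

Line \eqref{eq:perturb} and the formula for $\cL(x)$ are immediate from \eqref{eq:R} and \eqref{eq:nablaV}. Line \eqref{eq:nablaV} also gives
\[ \cL(W)=2\big(|V|^2-\langle V,x\rangle\big)\cN+b(n-2\cN)+\sum_j\pi_j\omega_j-\ch(x)\cb(\tau). \]
Since $|V|^2-\langle V,x\rangle\geq(|V|^2-1)/2\geq b$, this proves \eqref{eq:L}.
\end{proof}

\begin{remark}
If $h=0$ and $w$ is the cosine of the latitude, then $(W,V)$ corresponds to the connection and the potential used in \cite{WX} for two antipodal punctures. If $w=h=1$, the connection is flat and $\cR_V=(n-1)\cN$. We shall use the second choice away from $\Sigma$.
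\end{remark}

\section{Scalar curvature rigidity for complements of thin sets}\label{sec:criterion}

Let $\Sigma\subset\sph^n$ be closed and non-empty. We write $\Omega=\sph^n\setminus\Sigma$ and $d=\dist(\cdot,\Sigma)$.

\begin{definition}\label{def:thin}
Let $M\geq1$, $r>0$ and $U=\{d<r\}$. We say that $\Sigma$ is \emph{$(M,r)$-thin} if the following hold.
\begin{enumerate}[label=$(\arabic*)$]
\item There are a smooth function $\rho$ and a function $\Lambda$ on $U\setminus\Sigma$ such that
\begin{gather*}
d/M\leq\rho\leq d,\qquad (M\rho)^{-2}\leq\Lambda\leq\rho^{-2},\\
|\nabla\log\rho|^2\leq\Lambda,\qquad |\Hess\log\rho-\Lambda g_{st}|_1\leq n\Lambda/3.
\end{gather*}
\item There is a smooth map $G\colon\sph^n\to\sph^n$ with $|G-x|\leq1/10$ and $|dG|_1\leq2n$, and a smooth homotopy $G_t\colon U\to\sph^n$ from $G_0=G|_U$ to a constant map with $|dG_t|_1\leq n/4$ for all $t\in[0,1]$.
\end{enumerate}
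\end{definition}

\begin{theorem}\label{thm:criterion}
There is a universal constant $C_0$ with the following property. Suppose that $\Omega$ is connected and that $\Sigma$ is $(M,r)$-thin, where $C_0M^2/n\leq r\leq1$. Then every map $f\colon N\to\Omega$ as in Definition \ref{def:removable} is a local isometry. If $\Omega$ is simply connected, then $\Sigma$ is removable.
\end{theorem}

We assume these hypotheses for the rest of the section, with $C_0$ sufficiently large. Note that $n\geq C_0M^2$.

\subsection{The connection and the potentials}
Set
\[ \varepsilon=\frac{100M}n,\qquad\beta=\frac{\varepsilon^2}2,\qquad\rho_0=\frac r{3M},\qquad\rho_1=\frac\varepsilon{2M}. \]
Then $\varepsilon/\rho_0\leq300/C_0$, so $\rho_1<\rho_0/2$. Fix a smooth function $\zeta_0\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
\[ \zeta=\zeta_0(\rho/\rho_0),\qquad u=\beta\zeta\log(\rho/\rho_0). \]
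Both functions vanish where $d>r/3$, and we extend them by zero to $\Omega$. Note that $e^u\to0$ at $\Sigma$, and that $K_0=\Omega\setminus\{\rho<\rho_1\}$ is compact. Let $0<\alpha\leq\frac12\min_{K_0}e^u$. On $\Omega_\alpha=\{e^u>\alpha\}$ we define
\[ w=e^u-\alpha,\qquad h=w+\frac{\varepsilon\zeta e^u}\rho,\qquad E=\frac{e^u}w,\qquad b=\beta\zeta^2E\Lambda. \]
Thus $E\geq1$ everywhere and $E\leq2$ on $K_0$. Let $V,W,\tau,\Pi$ be as in Proposition \ref{prop:key}. Explicitly,
\[ W=mx-E\nabla u,\qquad m=\varepsilon\zeta E/\rho. \]
In particular, $W=0$ where $d>r/3$.

\begin{lemma}\label{lem:W}
On $\Omega_\alpha$ we have
\begin{gather*}
|V|^2\geq1+2b,\qquad m\leq M(1+b),\qquad|W|\leq2M(1+b),\\
\Pi+2|\tau|\leq(n-1)\Big(\frac b2+\frac1{10}\Big).
\end{gather*}
On $\Omega_\alpha\setminus K_0$ we also have $b\geq1$ and $|W|\leq2m$.
\end{lemma}
\begin{proof}
Since $\Lambda\leq\rho^{-2}$ and $E\geq1$, we have $m^2\geq2b$. Hence $|V|^2\geq(1+m)^2\geq1+2b$.

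Suppose that $\rho\leq\rho_0/2$, so that $\zeta=1$. Then $E|\nabla u|\leq\beta E/\rho\leq m$, which gives $|W|\leq2m$. Moreover, $b\geq\varepsilon^2E/(2M^2\rho^2)$. If $\rho<\rho_1$, this gives $b\geq1$ and $m\leq Mb$. If $\rho\geq\rho_1$, it gives $m^2\leq2M^2Eb\leq4M^2b$, so $m\leq M(1+b)$. Next,
\begin{gather*}
w^{-1}\Hess w=\beta E\,(\Hess\log\rho+\beta\,d\log\rho\otimes d\log\rho),\\
\tau=E\Big(\beta-(1-\beta)\frac\varepsilon\rho\Big)\nabla\log\rho.
\end{gather*}
Therefore $\Pi\leq(n/3+1)b$ and
\[ |\tau|\leq\varepsilon E\sqrt\Lambda/\rho\leq\varepsilon ME\Lambda=nb/50. \]
As $n$ is large, $\Pi+2|\tau|\leq(n-1)b/2$.

Suppose that $\rho_0/2\leq\rho\leq\rho_0$. Here $E\leq2$, $|\nabla\log\rho|\leq2/\rho_0$ and $|\Hess\log\rho|_1\leq6n/\rho_0^2$. Also $1/\rho_0\leq n$. So $m$, $|W|$, $b$, $\Pi/n$ and $|\tau|/n$ are all bounded by a universal multiple of $\varepsilon/\rho_0\leq300/C_0$, and the claims hold when $C_0$ is large. Elsewhere these five quantities vanish.
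\end{proof}

Put
\[ \Gamma=G-x,\qquad\eta=\frac1{16M},\qquad\sigma_0=\frac{\eta^2}4. \]

\begin{lemma}\label{lem:near}
Let $y\geq1-\eta$, $0\leq\sigma\leq\sigma_0$ and $\kappa>0$ be constants, and let
\begin{equation}\label{eq:Ynear}
Y=yx+\sigma\Gamma+(1+\sigma+\kappa)W.
\end{equation}
Then on $U\cap\Omega_\alpha$ the pair $(W,Y)$ satisfies
\[ \frac{\cR}{n-1}\geq\frac14\cN+\frac{n\sigma}8-\frac{n\kappa}{20}\mathbf 1_{K_0}+\frac n4|Y-V|^2. \]
\end{lemma}
\begin{proof}
We apply \eqref{eq:perturb} to $Z=(y-1)x+\sigma(\Gamma+W)+\kappa W$. By Proposition \ref{prop:key} and Lemma \ref{lem:W},
\[ \frac{\cR_V}{n-1}\geq\frac{1+b}2\cN,\qquad\frac{y-1}2\cL(x)\geq-\frac{1+b}8\cN,\qquad\cL(W)\geq n\Big(\frac b2-\frac1{10}\Big). \]
In particular, $\cL(W)\geq-\frac n{10}\mathbf 1_{K_0}$. Since $\nabla^W_v\Gamma=dG(v)-v+\langle W,\Gamma\rangle v-\langle v,\Gamma\rangle W$, we have
\[ \cL(\Gamma)=n\langle x,\Gamma\rangle+2\langle W,\Gamma\rangle\cN+n-2\cN-\sum_j\ch(dG(e_j))\cb_j+\ch(W)\cb(\Gamma^\top), \]
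where $\Gamma^\top$ is the tangential part of $\Gamma$. Now $|\Gamma|\leq1/10$, $|dG|_1\leq n/4$ on $U$, and $|W|\leq2M(1+b)\leq 2n(1+b)$. It follows that
\[ \cL(\Gamma)\geq\frac{9n}{20}-\frac{nb}5-3M(1+b)\cN. \]
Thus $\cL(\Gamma+W)\geq n/4-3M(1+b)\cN$. Since $\frac32\sigma M\leq\frac18$, the lemma follows by adding these estimates.
\end{proof}

We also need potentials for the flat connection. Choose a smooth $\varphi\colon\sph^n\to[0,1]$, supported in $U$, with $\varphi=1$ on $\{d\leq r/2\}$ and $|\nabla\varphi|\leq3/r$. For $0\leq\theta<\pi/2$, put $\psi_\theta=\tan(\theta\varphi)$. Then
\begin{equation}\label{eq:psi}
|\nabla\psi_\theta|\leq\frac5r(1+\psi_\theta^2).
\end{equation}
For $C_0$ large, this gives $\frac2n|\nabla\psi_\theta|\leq\frac{\sigma_0}{10}(1+\psi_\theta^2)$. In view of \eqref{eq:flat}, we set
\[ \cF(Y)=1+|Y|^2-\frac2n|dY|_1. \]

\begin{lemma}\label{lem:far}
Let $\psi=\psi_\theta$, $0\leq\sigma\leq\sigma_0$, $\sigma\leq z\leq1-\eta$ and $0\leq t\leq1$, and let
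\begin{equation}\label{eq:Yfar}
Y=(z+\psi)x+(\sigma+t\psi)\Gamma.
\end{equation}
Then $\cF(Y)\geq\eta^2/4$ where $\psi=0$. If $\sigma=\sigma_0$, or if $t=1$ and $z=\sigma$, then $\cF(Y)>0$ on $\sph^n$.
\end{lemma}
\begin{proof}
Where $\psi=0$ we have $\nabla\psi=0$. Hence $|dY|_1\leq(z+\sigma)n$ and $|Y|^2\geq z^2-\sigma/5$ there, and $\cF(Y)\geq(1-z)^2-3\sigma\geq\eta^2/4$.

It remains to prove the second claim on $U$. Put $y=z+\psi$ and $y'=\sigma+t\psi$. In both cases $\min\{\sigma_0,y\}\leq y'\leq y$. Since $Y=(y-y')x+y'G$, we have
\[ |dY|_1\leq(y-y')n+y'n/4+|\nabla\psi|,\qquad|Y|^2\geq y^2-yy'/5. \]
Therefore
\[ \cF(Y)\geq(1-y)^2+y'\Big(\frac32-\frac y5\Big)-\frac{\sigma_0}{10}(1+y^2). \]
The sum of the first two terms is at least $1/4$ if $y\leq1/2$, at least $\sigma_0$ if $1/2\leq y\leq2$, and at least $y^2/20$ if $y\geq2$. In each case it is at least $\sigma_0(1+y^2)/5$.
\end{proof}

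\subsection{Proof of Theorem \ref{thm:criterion}}
Suppose that $f$ is not a local isometry. Then there are a small ball $\mathcal O\subset N$ and $\delta_0>0$ such that $n-|df|_1\geq\delta_0$ on $\mathcal O$. Fix a compact connected smooth domain $K\subset N$ containing $\mathcal O$ and $f^{-1}(K_0)$. Fix a regular value $\alpha$ of $e^u\circ f$ with
\[ 0<\alpha\leq\tfrac12\min_{K_0}e^u,\qquad\alpha<\min_Ke^u\circ f. \]
This determines $W$. For $\alpha'$ slightly larger than $\alpha$, the set
\[ X=\{e^u\circ f\geq\alpha'\} \]
is a compact manifold with boundary containing $K$. Each component of $X$ has non-empty boundary, because $N$ is connected and non-compact. Also, $f(\partial X)$ is disjoint from $K_0$.

We define a loop of pairs on $X$. It depends on parameters $\kappa$, $\alpha'$, $\theta_1$ and $\lambda$, which will be chosen in this order. In stages (a)--(c) the connection is given by $W$, and in stages (e)--(g) it is flat.
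\begin{enumerate}[label=(\alph*)]
\item Take $Y$ as in \eqref{eq:Ynear} with $\sigma=0$, and decrease $y$ from $\lambda$ to $1-\eta$.
\item Increase $\sigma$ from $0$ to $\sigma_0$.
\item Add $\psi_\theta x$ to $Y$, and increase $\theta$ from $0$ to $\theta_1$. From now on $\psi=\psi_{\theta_1}$.
\item Replace $W$ by $tW$, both in the connection and in $Y$, and decrease $t$ from $1$ to $0$. We arrive at \eqref{eq:Yfar} with $(z,\sigma,t)=(1-\eta,\sigma_0,0)$.
\item In \eqref{eq:Yfar}, decrease $z$ to $\sigma_0$, then increase $t$ to $1$, and then decrease $z=\sigma$ to $0$. We arrive at $Y=\psi G$.
\item Follow $\psi G_t$, extended by zero, to $\psi e$, where $e=G_1$ is constant. Then follow $(z+\psi)e$ as $z$ increases from $0$ to $\lambda$.
\item Move linearly to $\lambda e$. Then follow $\lambda J_t$, where $J_t\colon\Omega\to\sph^n$ is a smooth homotopy from $e$ to the inclusion. Such a homotopy exists because $\Sigma\neq\emptyset$.
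\item Follow the pairs $(tW,\lambda x+t(1+\kappa)W)$, $0\leq t\leq1$, back to the start of (a).
\end{enumerate}
After a reparametrization the loop is smooth. We show that it contradicts Lemma \ref{lem:index}.

\medskip
\textbf{The choice of $\kappa$.} Let $\kappa<\sigma_0$. We use Lemma \ref{lem:near} on $\{d<r/2\}$, where $\psi_\theta$ is constant. On $\{d>r/3\}$, where $W=0$, we use \eqref{eq:flat} and Lemma \ref{lem:far} in stages (b) and (c). In stage (a) we use there the formula
\[ \cR=(n-1)\big(y\,\cN+\tfrac n4(y-1)^2\big), \]
which follows directly from \eqref{eq:R}. We find that $\cR>0$ in stage (c). The same holds in stage (a) when $y\geq2$, since then $|Y-V|\geq\langle Y-V,x\rangle\geq1$.

Call the remaining pairs of stages (a) and (b) \emph{critical}. As $\cN\leq n$, the same estimates show that they satisfy $\cR\geq\frac{\eta^2}{16}\cN-n^2\kappa\mathbf 1_{K_0}$. By Lemmas \ref{lem:integral} and \ref{lem:isometry}, a solution $s$ for a critical pair satisfies
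\begin{equation}\label{eq:critical}
\int_X|\cQ s|^2+\frac{\eta^2\delta_0}{32}\int_{\mathcal O}|s|^2+\frac12\int_{\partial X}\cH|s|^2\leq n^2\kappa\int_K|s|^2.
\end{equation}
Over $K$, the connections $\cQ$ of the critical pairs belong to a compact family, parametrized by $y\in[1-\eta,2]$ and $\sigma,\kappa\in[0,\sigma_0]$. So there is a constant $C_K$, independent of $\kappa$ and $\alpha'$, with
\begin{equation}\label{eq:poincare}
\int_K|s|^2\leq C_K\int_K|\cQ s|^2+C_K\int_{\mathcal O}|s|^2
\end{equation}
for all sections $s$; compare \cite[Section 2.2]{WX}. Indeed, otherwise the Rellich lemma would produce a non-zero section that is parallel for one of these connections and vanishes on $\mathcal O$. This is impossible, as $K$ is connected.

Fix $\kappa$ so small that $2n^2\kappa C_K\leq\min\{1,\eta^2\delta_0/32\}$. If $\cH>0$, then \eqref{eq:critical} and \eqref{eq:poincare} give $\cQ s=0$ on $X$ and $s=0$ on $\partial X$. Hence $s=0$.

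\medskip
\textbf{The choice of $\alpha'$.} We claim that $\cH>0$ in stages (a)--(c), for all $\theta_1$ and $\lambda$, once $\alpha'$ is close to $\alpha$. In this paragraph $C$ denotes constants independent of $\alpha'$, $\theta_1$ and $\lambda$.

Since $\alpha$ is a regular value and $f$ is proper, $|\nabla\nu|\leq C$ on $\partial X$. The map $wW=\varepsilon\rho^{-1}e^ux-\nabla e^u$ is smooth and nowhere zero near $\{e^u=\alpha\}$, and $w=\alpha'-\alpha$ is constant on $\partial X$. Hence $|W|\to\infty$ uniformly on $\partial X$ as $\alpha'\to\alpha$, and $|\partial_{f_*e_j}W|\leq C|W|$ for $j<n$.

Near $f(\partial X)$, the potential has the form \eqref{eq:Ynear} with $y$ constant. Its part $Y^0=yx+\sigma\Gamma$ satisfies $|dY^0|\leq C|Y^0|$ and, by Lemma \ref{lem:W},
\begin{equation}\label{eq:acute}
\langle Y^0,W\rangle\geq(y-\sigma/5)\,m\geq0.
\end{equation}
Thus $|Y|\geq\max\{|Y^0|,(1+\kappa)|W|\}$, and so $|\partial_{f_*e_j}\widehat Y|\leq C$ for $j<n$. We conclude that $\cH\geq(n-1)(\kappa|W|-C)$. This proves the claim, and we fix $\alpha'$ accordingly.

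\medskip
\textbf{The choice of $\theta_1$ and $\lambda$.} Now $X$ is fixed. In stage (d) nothing changes on $\{d>r/3\}$. On $f(X)\cap\{d<r/2\}$, the potential is $(\tan\theta_1)x$ plus a term that is bounded in $C^1$ independently of $\theta_1$. The term $|Y|^2$ therefore dominates \eqref{eq:R}, and $\cR>0$ when $\theta_1$ is close to $\pi/2$. In stage (e) we have $\cR>0$ by Lemma \ref{lem:far}. In stage (f),
\[ \cF(Y)\geq1+\psi^2-\frac\psi2-\frac{\sigma_0}{10}(1+\psi^2)>0. \]
On $\partial X$, throughout stages (d)--(f), $|Y|\to\infty$ uniformly as $\theta_1\to\pi/2$, while $W$ and $d\widehat Y$ remain bounded. So we may fix $\theta_1$ such that $\cR>0$ and $\cH>0$ in these stages. For the same reasons, $\cR>0$ and $\cH>0$ in stages (g) and (h) once $\lambda$ is large.

By Lemmas \ref{lem:integral} and \ref{lem:isometry}, a pair with $\cR>0$ and $\cH>0$ has no non-zero solution. The critical pairs were treated above. Hence no pair in the loop has a non-zero solution.

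\medskip
\textbf{The degree.} Let $Y^0$ be the loop of potentials obtained by deleting all multiples of $W$. By \eqref{eq:acute}, the linear homotopy from $Y$ to $Y^0$ has no zero on $\partial X\times\sph^1$. So the degree of $\widehat Y$ is the total multiplicity of the zeros of $Y^0$ on $X\times\sph^1$.

There are no zeros in stages (g) and (h). In stages (a)--(f), $Y^0$ is defined on the whole sphere, and is a homotopy from $\lambda x$ to $(\lambda+\psi)e$. The normalizations of these two maps have degrees $1$ and $0$. The zeros of this homotopy in $\sph^n\times[0,1]$ therefore have total multiplicity $\pm1$. None of them lies over $\{d\leq r/2\}$, and $X$ contains $f^{-1}(\{d\geq r/2\})$. After pulling back by $f$, the total multiplicity is $\pm\deg f\neq0$.

This contradicts Lemma \ref{lem:index}, so $f$ is a local isometry. Being proper, it is a covering map. If $\Omega$ is simply connected, then $f$ is an isometry. \qed

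\section{Scalar curvature rigidity of punctured spheres}\label{sec:rigid}

In this section, we show that the sets in Theorems \ref{thm:main} and \ref{thm:many} are thin. We may assume $\Sigma\neq\emptyset$, since the empty set is covered by Llarull's theorem. For $o\in\sph^n$, we use the following contraction of $\sph^n\setminus\{o\}$:
\begin{equation}\label{eq:contraction}
H_t(y)=\frac{(1-t)y-to}{|(1-t)y-to|},\qquad\|dH_t(y)\|\leq\frac2{|y-o|}.
\end{equation}
The bound holds because $|(1-t)y-to|^2=(1-2t)^2+t(1-t)|y-o|^2\geq|y-o|^2/4$.

\subsection{Separated points and submanifolds}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\iota$ be the minimum of $1$ and the normal injectivity radius. The latter is at most $\pi$, so $1\geq\iota\geq C(k+1)/(\pi n)$. In particular $k+1\leq\pi n/C$. For $C$ large, $\Sigma$ has codimension at least three, so $\Omega$ is connected and simply connected. Put $r=\iota/30$, so that $r\geq C_0/n$ for $C$ large. By Theorem \ref{thm:criterion}, it suffices to show that $\Sigma$ is $(1,r)$-thin.

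Let $v$ be a unit normal vector of $\Sigma$. The principal curvatures in the direction $v$ are $\cot\vartheta_i$ with $\vartheta_i\in[\iota,\pi-\iota]$, and there are at most $k$ of them. At the point $\exp(d\cdot v)$, where $0<d\leq\iota/2$, the Hessian of $d$ has the eigenvalue $0$ in the radial direction, the eigenvalues $-\cot(\vartheta_i-d)$, and otherwise the eigenvalue $\cot d$. We have $|\cot(\vartheta_i-d)|\leq2/\iota\leq1/d$ and $|d^{-1}\cot d-d^{-2}|\leq1$. Hence, on $U\setminus\Sigma$,
\[ |\Hess\log d-d^{-2}g_{st}|_1\leq\frac{2k+2}{d^2}+n\leq\frac n{3d^2}. \]
So condition (1) of Definition \ref{def:thin} holds with $\rho=d$ and $\Lambda=d^{-2}$.

Choose a smooth function $\phi$ with $\phi=0$ on $[0,r]$, $\phi(d)=d$ for $d\geq3r$, $0\leq\phi(d)\leq d$ and $0\leq\phi'\leq2$. Define $G(\exp(d\cdot v))=\exp(\phi(d)v)$ for $d\leq3r$, and let $G$ be the identity elsewhere. Then $|G-x|\leq3r\leq1/10$. For $d\leq 3r$, the singular values of $dG$ are
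\[ \phi'\leq2,\qquad\frac{\sin\phi}{\sin d}\leq1,\qquad\frac{\sin(\vartheta_i-\phi)}{\sin(\vartheta_i-d)}\leq\frac{\vartheta_i-\phi}{\vartheta_i-d}\leq2. \]
Thus $|dG|_1\leq2n$ everywhere. On $U$, the map $G$ takes values in $\Sigma$ and $|dG|_1\leq2k$. Take $o=\exp(\frac\iota2v)$ for some $v$. Then $|y-o|\geq\iota/4$ for all $y\in\Sigma$. By \eqref{eq:contraction}, the homotopy $G_t=H_t\circ G$ satisfies $|dG_t|_1\leq16k/\iota\leq n/4$ on $U$. This proves condition (2).
\end{proof}

\subsection{Arbitrary finite sets}
For an arbitrary finite set, we replace the distance function and the nearest point projection by averaged versions. For probability weights $q_i$ and vectors $v_i$ with mean $\bar v=\sum q_iv_i$, write
\[ \Cov(v_i)=\sum_iq_i(v_i-\bar v)\otimes(v_i-\bar v). \]
This tensor is non-negative, and its trace is at most $\sum q_i|v_i|^2$.

\begin{proof}[Proof of Theorem \ref{thm:many}]
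Let $\Sigma=\{y_i\}$ have at most $\gamma^n$ points, where $\gamma=c\log n$ and $c\leq1$. Since $\Sigma\neq\emptyset$, we have $\gamma\geq1$. By taking $c$ small, we may therefore assume that $n$ exceeds any given universal constant. Set
\[ M=2\gamma^4,\qquad r=n^{-7/8},\qquad\ell=n^{-1/9}. \]
Then $r\geq C_0M^2/n$, and it suffices to show that $\Sigma$ is $(M,r)$-thin.

\medskip
\textbf{The function $\rho$.} Let $r_i=|x-y_i|$ and $p=n/4$, and put
\[ \rho=\Big(\sum_ir_i^{-p}\Big)^{-1/p},\qquad q_i=(\rho/r_i)^p,\qquad\Lambda=\sum_iq_ir_i^{-2}. \]
We have $\gamma^{-4}\min r_i\leq\rho\leq\min r_i$. Hence $d/M\leq\rho\leq d$ and $\Lambda\leq\rho^{-2}$. H\"older's inequality gives $\Lambda\geq(\#\Sigma)^{-2/p}\rho^{-2}\geq(M\rho)^{-2}$. Since $\nabla\log\rho=\sum q_i\nabla\log r_i$, we also have $|\nabla\log\rho|^2\leq\Lambda$. Finally,
\begin{gather*}
\Hess\log r_i=\big(r_i^{-2}-\tfrac12\big)g_{st}-2\,d\log r_i\otimes d\log r_i,\\
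\Hess\log\rho=\sum_iq_i\Hess\log r_i-p\Cov(d\log r_i).
\end{gather*}
It follows that $|\Hess\log\rho-\Lambda g_{st}|_1\leq n/2+(p+2)\Lambda$. On $U$ this is at most $n\Lambda/3$, because $\Lambda\geq(Mr)^{-2}$ is large. This proves condition (1).

\medskip
\textbf{The map $G$.} For $x\in\R^{n+1}$ and $t$ between $t_0=n^{-7/4}=r^2$ and $t_1=n^{-5/4}$, put
\[ Z_t(x)=\frac1n+\sum_ie^{-|x-y_i|^2/2t},\qquad P_t(x)=\frac{|x|^2}2+t\log Z_t(x). \]
We now give the vector $v_i=y_i-x$ the weight $q_i=e^{-|v_i|^2/2t}/Z_t$, and the vector $v_0=0$ the remaining weight $q_0=1/(nZ_t)$. The Euclidean gradient of $P_t$ is $P_t'=x+\sum q_iv_i$, and its Euclidean Hessian is $P_t''=q_0I+t^{-1}\Cov(v_i)\geq0$. Hence
\begin{equation}\label{eq:trace}
|P_t''|_1=\tr P_t''\leq(n+1)q_0+\frac1t\sum_iq_i|v_i|^2=(n+1)q_0+2t\,\partial_t\log Z_t.
\end{equation}
The last term can be integrated against $dt/t$, so we average over all scales. On $\sph^n$, define
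\[ \widetilde G=\frac2{\log n}\int_{t_0}^{t_1}P_t'\,\frac{dt}t,\qquad G=\widetilde G/|\widetilde G|. \]
The points with $|v_i|>\ell$ contribute at most $\gamma^n\exp(-n^{37/36}/2)\leq n^{-2}$ to $Z_t$, so their total weight is at most $1/n$. Therefore $|\widetilde G-x|\leq2\ell$ and $|G-x|\leq4\ell\leq1/10$.

Let $k(x)$ be the number of $i$ with $|x-y_i|\leq\ell$. Then $Z_{t_1}\leq k(x)+1$ and $Z_{t_0}\geq1/n$. Integrating \eqref{eq:trace} gives
\[ |dG|_1\leq\frac1{1-2\ell}\Big((n+1)\sup_tq_0+4+\frac{4\log(k(x)+1)}{\log n}\Big). \]
Since $\log k(x)\leq n\log\log n$ whenever $k(x)\geq 1$, we have $|dG|_1\leq2n$ everywhere. On $U$ we have $Z_t\geq e^{-1/2}$, hence $q_0\leq2/n$, and so
\begin{equation}\label{eq:dG}
|dG|_1\leq8+\frac{5\log(k(x)+1)}{\log n}\qquad\text{on }U.
\end{equation}

\medskip
\textbf{The contraction.} For $y\in\sph^n$, the set $\{o:|o-y|\leq a\}$ has normalized volume at most $a^n$. This is trivial for $a\geq1$. For $a<1$ it holds because a cap of radius $\vartheta\leq\pi/2$ has normalized volume at most $\sin^n\vartheta$. Hence, for $\mu>0$, the mean of $e^{-\mu|o-y|}$ over $o\in\sph^n$ is at most $n!/\mu^n$. Taking $\mu=3\gamma n$, we find a point $o$ with
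\[ \sum_ie^{-3\gamma n|o-y_i|}\leq3^{-n}. \]
In particular $|o-y_i|\geq1/(3\gamma)$ for all $i$, and at most $e^{3\gamma na}$ points satisfy $|o-y_i|\leq a$.

Let $x\in U$ and $a=|x-o|$. Then $a\geq1/(4\gamma)\geq8\ell$. It follows that $|G(x)-o|\geq a/2$ and $k(x)\leq e^{6\gamma na}$. As $\gamma na\geq n/4$, line \eqref{eq:dG} gives
\[ |dG|_1\leq\frac{40\gamma na}{\log n}=40\,cna. \]
By \eqref{eq:contraction}, the homotopy $G_t=H_t\circ G$ satisfies $|dG_t|_1\leq160\,cn\leq n/4$ on $U$ when $c$ is small. This proves condition (2), and Theorem \ref{thm:criterion} finishes the proof.
\end{proof}

\section{Large scalar curvature on complements of dense sets}\label{sec:counter}

In this section, we prove Theorems \ref{thm:counter} and \ref{thm:nets}. For the first, we make a bounded conformal change whose scalar curvature is at least a multiple of $n^2/\delta^2$ near the walls of the Voronoi cells of a net. We then stretch this region over the complement of the net, with Lipschitz constant $O(n)$.

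\begin{proof}[Proof of Theorem \ref{thm:counter}]
We may assume that $\delta\leq10^{-9}/n$, since otherwise $g=g_{st}$ works for small $c$. Let $\Sigma_0=\{y_i\}$ be a maximal subset of $\Sigma$ with $|y_i-y_j|\geq\delta$ for $i\neq j$. It suffices to construct $g$ on $\sph^n\setminus\Sigma_0$. For $x\in\sph^n$, put
\[ r_i=|x-y_i|,\qquad t=\frac{\delta^2}{10^4\,n},\qquad Z=\sum_ie^{-r_i^2/2t},\qquad q_i=\frac{e^{-r_i^2/2t}}Z. \]
By maximality, $\min r_i\leq2\delta$. By comparing volumes of balls in $\R^{n+1}$, at most $(2j+3)^{n+1}$ indices satisfy $r_i<(j+1)\delta$. Summing over the shells $j\delta\leq r_i<(j+1)\delta$, we obtain $e^{-2\delta^2/t}\leq Z\leq e^{3n}$ and
\begin{equation}\label{eq:moment}
\sum_iq_ir_i^4\leq81\delta^4+\delta^4\sum_{j\geq3}(j+1)^4(2j+3)^{n+1}e^{-5000n(j^2-4)}\leq100\,\delta^4.
\end{equation}
In particular $\sum q_ir_i^2\leq10\delta^2$. Set
\[ \bar y=\sum_iq_iy_i,\qquad v=\tr\Cov(y_i)=\sum_iq_i|y_i-\bar y|^2. \]
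Then $|\bar y-x|\leq4\delta$ and $v\leq10\delta^2$.

\medskip
\textbf{The conformal factor.} Let $P=-t\log Z$. Then $|P|\leq2\delta^2$ and $|\nabla P|^2\leq10\delta^2$. Since $r_i^2/2=1-\langle x,y_i\rangle$, we have
\[ \Delta P=n\langle x,\bar y\rangle-\frac1t\big(v-\Cov(y_i)(x,x)\big). \]
By \eqref{eq:moment}, $\Cov(y_i)(x,x)\leq25\delta^4\leq nt$. Hence $\Delta P\leq-2n$ on the set $\{v\geq4nt\}$. Put $u=P/(10\delta^2)$ and $g_1=e^{2u}g_{st}$. Then $|u|\leq1/5$, and on $\{v\geq4nt\}$ we have
\begin{equation}\label{eq:g1}
\begin{split}
\Sc_{g_1}&=(n-1)e^{-2u}\big(n-2\Delta u-(n-2)|\nabla u|^2\big)\\
&\geq(n-1)e^{-2/5}\,\frac{3n}{10\,\delta^2}\geq\frac{n^2}{10\,\delta^2}.
\end{split}
\end{equation}

\medskip
\textbf{The diffeomorphism.} Let $\widetilde\Phi=\bar y+(x-\bar y)/200$ and $\Phi=\widetilde\Phi/|\widetilde\Phi|$. Then $|\widetilde\Phi-x|\leq4\delta$. The differential of $\widetilde\Phi$ is the restriction to $T_x\sph^n$ of the symmetric matrix
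\[ A=\frac{199}{200\,t}\Cov(y_i)+\frac1{200}I,\qquad\frac1{200}\leq A\leq1+10^5n. \]
We have
\[ \langle A^{-1}\widetilde\Phi,x\rangle\geq(1+10^5n)^{-1}-800\,\delta>0. \]
So $\widetilde\Phi(x)\notin A(T_x\sph^n)$, and $d\Phi$ is invertible everywhere. Since $\sph^n$ is simply connected, $\Phi$ is a diffeomorphism. Its Lipschitz constant is at most $2(1+10^5n)$.

If $v<4nt$, then $|\bar y-y_i|<\delta/50$ for some $i$. This gives $|\widetilde\Phi-y_i|\leq\delta/25$ and $\dist(\Phi(x),y_i)<\delta/6$. Let $\Omega'$ be the complement of the closed balls of radius $\delta/6$ about the points $y_i$. We have shown that \eqref{eq:g1} holds on $N=\Phi^{-1}(\Omega')$.

The open balls of radius $\delta/2$ about the $y_i$ are disjoint. Moving points radially inward in each of them, we obtain a diffeomorphism $\Theta\colon\Omega'\to\sph^n\setminus\Sigma_0$ with $\|d\Theta\|\leq2$. Then $\Theta\circ\Phi\colon N\to\sph^n\setminus\Sigma_0$ is a diffeomorphism, and $(\Theta\circ\Phi)^*g_{st}\leq(10^6n)^2g_1$. Let $g$ be the push-forward of $(10^6n)^2g_1$ under this diffeomorphism. Then $g\geq g_{st}$, and $\Sc_g\geq10^{-13}\delta^{-2}$ by \eqref{eq:g1}.

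Finally, a $\delta$-net has at most $(1+\pi/\delta)^{n+1}$ points. Taking $\delta$ to be a small universal multiple of $1/n$ proves the last assertion.
\end{proof}

The metrics just constructed are neither complete nor uniformly equivalent to $g_{st}$. Thus the additional hypotheses in \cite{GromovFour, CLZ, WXinfty} cannot be dropped for general finite sets.

\begin{proof}[Proof of Theorem \ref{thm:nets}]
The lower bound follows from Theorem \ref{thm:counter} and the choice $g=g_{st}$. Let $C_1$ be the constant of Theorem \ref{thm:main}. If $\delta\geq2C_1/n$, then $\mathfrak S(\Sigma)=n(n-1)$. Otherwise $n<2C_1/\delta$, so it suffices to prove that
\[ \mathfrak S(\Sigma)\leq(2n+600/\delta)^2. \]
Suppose not, and put $r=\delta/60$. Then there are a metric $g\geq g_{st}$ and a number $\mu>2+10/(nr)$ with $\Sc_g\geq\mu^2n(n-1)$. Let $X=\{d\geq r/4\}$, with the metric $\bar g=\mu^2g$, and let $f$ be the inclusion. Then $\Sc_{\bar g}\geq n(n-1)$ and $\|df\|\leq1/\mu$.

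Define $G$ and $G_t$ as in the proof of Theorem \ref{thm:main}, with $k=0$ and $\iota=\delta/2$. In every dimension, $|dG|_1\leq2n$ and each $G_t$ is locally constant on $U$. Let $e=G_1$, and let $\psi=\psi_\theta$ be as in \eqref{eq:psi}. Take $W=0$, and let $Y$ run through the following potentials: $(z+\psi)G$ with $z$ decreasing from $\lambda$ to $0$, then $\psi G_t$, then $(z+\psi)e$ with $z$ increasing from $0$ to $\lambda$. By \eqref{eq:psi}, all of them satisfy
\[ 2|dY|_1\leq(2n+10/r)(1+|Y|^2). \]
Hence $\cR(df)>0$ by \eqref{eq:flat}. Also $\cH>0$ if $\theta$ is close to $\pi/2$.

We close the loop by moving linearly to $\lambda e$, following $\lambda$ times a homotopy from $e$ to $G|_X$ in $\sph^n$, and moving linearly to $(\lambda+\psi)G$. For large $\lambda$ we have $\cR(df)>0$ and $\cH>0$ here as well. By Lemma \ref{lem:integral}, no pair in the loop has a non-zero solution. But the degree computation in the proof of Theorem \ref{thm:criterion} shows that $\deg\widehat Y=\pm1$. This contradicts Lemma \ref{lem:index}.
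\end{proof}

Theorems \ref{thm:main} and \ref{thm:counter} locate the critical spacing up to a universal factor. They do not determine the critical number of punctures. Let $m(n)$ be the least cardinality of a non-removable subset of $\sph^n$. Theorems \ref{thm:many} and \ref{thm:counter} give
\[ c\log n\leq m(n)^{1/n}\leq Cn. \]

\begin{question}
What is the order of growth of $m(n)^{1/n}$?
\end{question}

\end{document}
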